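\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\b}[1]{{\boldsymbol{#1}}}
\numberwithin{equation}{section}

\begin{document}

\title{Fast evaluation of Rankin--Selberg $L$-functions on ${\rm GL}(n)\times{\rm GL}(m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\pi'$ be fixed cusp forms of level one on ${\rm GL}(n)$ and ${\rm GL}(m)$, with $2\le m<n$. We show that $L(\frac12+it,\pi\times\pi')$ can be computed to any polynomial accuracy in $O(t^{mn(n-1)/(2n-1)+\varepsilon})$ bit operations, from the first $t^\varepsilon$ Dirichlet coefficients of the two forms. This saves a power of $t$ over the approximate functional equation for every such pair of ranks.
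\end{abstract}

\maketitle

\section{Introduction and statement of results}

The {\it Rankin--Selberg convolution} of cuspidal automorphic representations $\pi$ of ${\rm GL}(n)$ and $\pi'$ of ${\rm GL}(m)$, with Satake parameters $\alpha_{p,i}$ and $\alpha'_{p,j}$, is
\[
L(s,\pi\times\pi'):=\prod_p\prod_{i=1}^n\prod_{j=1}^m\left(1-\alpha_{p,i}\alpha'_{p,j}p^{-s}\right)^{-1}=:\sum_{\nu\ge1}\lambda(\nu)\nu^{-s}.
\]
All representations in this paper are defined over $\Q$, are unramified at every finite place, and have trivial central character. Examples come from Hecke--Maass cusp forms for ${\rm SL}_n(\Z)$ and from holomorphic cuspidal eigenforms of level one. For $m<n$ the convolution is entire and has a functional equation \cite{Co,JPSS}. Numerical values of $L$-functions are used to test the Riemann hypothesis and conjectures on zeros and special values \cite{Bo,Do,Ru}.

The general way to evaluate an $L$-function of degree $d$ at $\frac12+it$ is the approximate functional equation. It has about $t^{d/2}$ terms, the square root of the analytic conductor, and it needs as many Dirichlet coefficients. Farmer and Ryan \cite{FR} single out this demand for coefficients as the main obstacle in high degree. The fast Fourier transform lowers the average cost of many values \cite{Bo,OS}, but not the cost of one. For a single value, Hiary \cite{Hi} reached $t^{4/13+\varepsilon}$ operations for the Riemann zeta function. Vishe \cite{Vi} reached $t^{7/8+\varepsilon}$ for cusp forms on ${\rm GL}(2)$, by grouping the pieces of a long horocycle that nearly coincide modulo the modular group. We know of no published algorithm that breaks the square root barrier for Rankin--Selberg convolutions of general cusp forms.

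We give one for all $2\le m<n$. Set
\[
\theta:=\frac{n(n-1)}{2n-1}=\frac n2-\frac{n}{4n-2}.
\]
By a {\it cutoff} we mean a fixed smooth function, each derivative of which can be evaluated to $N$ bits in time polynomial in $N$. The usual functions built from $e^{-1/x}$ qualify. Our algorithms are deterministic. Their input consists of $t\ge2$ and the first $O(t^\varepsilon)$ Dirichlet coefficients of $L(s,\pi)$ and $L(s,\pi')$, all given to $O(\log t)$ bits. We begin with smoothed sums.

\begin{theorem}\label{T:sum}
Let $2\le m<n$, let $\varepsilon,B>0$, and let $w$ be a cutoff supported in $[\frac12,2]$. For $1\le N\le t^{n^2}$, the sum
\[
\sum_{\nu\ge1}\lambda(\nu)\nu^{-it}w\left(\frac\nu N\right)
\]
can be computed with error at most $t^{-B}$ in $O(t^{m\theta+\varepsilon})$ bit operations.
\end{theorem}

The cost does not depend on $N$, so we can afford sums long enough to need no dual sum. This leads to the main result.

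\begin{theorem}\label{T:main}
Let $2\le m<n$ and $\varepsilon,B>0$. Then $L(\frac12+it,\pi\times\pi')$ can be computed with error at most $t^{-B}$ in
\[
O_{\pi,\pi',\varepsilon,B}\left(t^{\frac{mn(n-1)}{2n-1}+\varepsilon}\right)
\]
bit operations.
\end{theorem}

For $(n,m)=(3,2)$, $(4,2)$, and $(4,3)$ the exponent drops from $3$, $4$, and $6$ to $\frac{12}5$, $\frac{24}7$, and $\frac{36}7$. In general it drops by more than $\frac m4$. The implied constants are large, and we make no claim about practical running times.

We compute the Rankin--Selberg integral for vectors of frequency about $t$, and reach these from fixed vectors by raising the frequency in small steps. At frequency $A^2$ a cusp form on ${\rm GL}(n)$ is described by about $A^{n(n-1)}$ numbers. On the other hand, the integral only sees its values near one closed orbit. We show that about $\sum_{s<n}t^{ms}A^{-s^2}+t^m$ numbers describe it there, even where the orbit enters the cusp. We use the first bound for $A<t^{m/(2n-1)}$ and the second otherwise.

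The idea of merging nearby points of an arithmetic quotient is Vishe's. Our vectors are microlocalized in the sense of Nelson and Venkatesh \cite{NV} and Nelson \cite{Ne}, and their construction imitates Rodier's approximation of Whittaker models \cite{Ro}. We prove the properties that we need directly. The treatment of Fourier coefficients in Section 5 is modeled on butterfly algorithms \cite{CDY}.

Section 2 collects notation, numerical tools, and facts about cusp forms. In Section 3 we construct the vectors and show how to shorten a list of points at which they are needed. Section 4 contains the count on closed orbits (see Theorem \ref{T:count}). Theorems \ref{T:sum} and \ref{T:main} are proved in Section 5.

\section{Preliminaries}

\subsection{Definitions and notation}
Let $e(x):=e^{2\pi ix}$, $G_k:={\rm GL}_k(\R)$, and $\Gamma_k:={\rm GL}_k(\Z)$. We embed $G_k$ in $G_{k+1}$ as the upper left block. Vectors are bold, $\b e_1,\b e_2,\dots$ are the standard columns, and $|X|$ is the largest absolute value of an entry of $X$. Let $U_k$ be the upper unipotent group and $P_k$ the group of matrices with last row $\b e_k^T$. The Lie algebras are $\mathfrak g_k,\mathfrak u_k,\mathfrak p_k$. We write $X=X^++X^-$ with $X^+\in\mathfrak u_k$ and $X^-$ lower triangular.

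Let $f$ be the matrix with ones directly below the diagonal and zeros elsewhere, and put
\[
\sigma(X):=\tr(fX)=\sum_iX_{i,i+1},\qquad d_k(y):=\diag\left(y^{k-1},\dots,y,1\right).
\]
On $U_k$ the map $\sigma$ is a homomorphism. The centralizer $\mathfrak z_k$ of $f$ is the algebra of lower triangular Toeplitz matrices. We have $\mathfrak g_k=\mathfrak p_k\oplus\mathfrak z_k$, and $\sigma$ vanishes on $\mathfrak z_k$ and on $[\mathfrak z_k,\mathfrak g_k]$.

Fix an integer $K$, large in terms of $n$, and then a large integer $M$. We may assume that $t$ is large. Choose a rational $\eta>0$ with $O(\log t)$ bits and set
\[
T:=\eta^{2K}=\frac t{2\pi}+O(1),\qquad A_j:=\eta^j,\qquad d_k:=d_k(T).
\]
Implied constants may depend on $\pi,\pi',K,M$, and the cutoffs. However, the exponents in $\eta^{O(1)}$ and $t^{O(1)}$ depend only on $n$. An error is {\it negligible} if it is $\ll t^{O(1)}\eta^{-M}$, and to {\it compute} a number means to find it up to a negligible error. At the end we choose $K$ so that $\eta^{O(1)}\le t^\varepsilon$, and then $M$ so that negligible errors are $o(t^{-B})$.

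A matrix $x$ is {\it moderate} if $|x|,|x^{-1}|\ll t^{O(1)}$. A {\it list} is a finite sequence of moderate rational matrices with entries of $O(\log t)$ bits. All arithmetic uses $O(\log t)$ bits, so its cost is absorbed in $\eta^{O(1)}$. The same holds for lattice reduction \cite{LLL} and for integer linear programming in fixed dimension \cite{Le}.

A Siegel set consists of the matrices $uao$, with $u$ in a fixed compact subset of $U_k$, with $a$ positive diagonal and $a_i\gg a_{i+1}$, and with $o$ orthogonal. A sufficiently large one meets every coset $\Gamma_kx$ \cite{Bor}. Since $a^{-1}ua$ is bounded, the moderate matrices lie, modulo $\Gamma_k$, in $O((\log t)^k)$ left translates of a fixed compact set. Hence, if $E$ lies in a fixed compact set and $x_1,\dots,x_N$ are moderate, then
\begin{equation}\label{E:pack}
\text{the sets }\Gamma_kx_iE\text{ are disjoint}\quad\Longrightarrow\quad N\ll\frac{(\log t)^k}{\vol(E)}.
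\end{equation}

\subsection{Quadrature and interpolation}

\begin{lemma}\label{L:num}
Let $d=O(1)$.
\begin{enumerate}
\item Let $H$ be smooth on $\R^d$ and supported in a cube of side $O(\log t)$. Suppose that its derivatives of order $l$ are $\ll_l\Omega^l$, where $\Omega\ge1$. Then a Riemann sum of mesh $\asymp(\Omega\eta)^{-1}$ gives $\int H$ with negligible error.
\item From $N$ vectors in $\Q^d$ one can select at most $d$, and write each of the $N$ vectors as a combination of them with coefficients $O(1)$, in $O(N)$ arithmetic operations.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Euler--Maclaurin summation formula in each variable; there are no boundary terms. For (2), repeatedly select the vector farthest from the span of those already selected. Back substitution bounds the coefficients by $2^d$.
\end{proof}

\subsection{Cusp forms and Whittaker functions}
We use the following standard facts (see \cite{Co}). A smooth vector of $\pi$ which is unramified at all finite places is a function $F$ on $\Gamma_n\backslash G_n$, invariant under scalars. On a Siegel set, $F$ and its right derivatives are $\ll_l(\max_ia_i/a_{i+1})^{-l}$ for every $l\ge0$. With
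\[
W_F(x):=\int_{U_n(\Z)\backslash U_n}F(ux)e(-\sigma(u))\,du
\]
we have
\begin{equation}\label{E:Four}
F(x)=\sum_{\gamma\in U_{n-1}(\Z)\backslash\Gamma_{n-1}}\ \sum_D\varrho(D)W_F(D\gamma x).
\end{equation}
Here $D=\diag(D_1,\dots,D_n)$ has positive integer entries with $D_{i+1}\mid D_i$ and $D_n=1$. The number $\varrho(D)\prod_{i<j}(D_i/D_j)^{1/2}$ is the product over $p$ of the Schur polynomials in the $\alpha_{p,i}$ with indices $({\rm ord}_pD_i)_i$ \cite{Sh}. The Jacobi--Trudi identity therefore expresses $\varrho(D)$ through the first $\det D$ Dirichlet coefficients of $L(s,\pi)$.

Every smooth function on $P_n$ that transforms by $e(\sigma(u))$ under $U_n$ and has compact support modulo $U_n$ is the restriction of some $W_F$ \cite[\S3]{JS}. Let $\omega$ be a compactly supported cutoff on the lower triangular matrices in $P_n$, equal to $1$ near the identity. Fix $\varphi$ in $\pi$ such that $W_\varphi(ux)=e(\sigma(u))\omega(x)$ for $u\in U_n$ and such $x$, and $W_\varphi=0$ on the rest of $P_n$. In the same way fix $\varphi'$ in the contragredient of $\pi'$. Everything proved for $\varphi$ in Sections 2 and 3 holds for $\varphi'$, with $m$ in place of $n$.

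\begin{lemma}\label{L:base}
At a point $x$ of a list, $\varphi(x)$ can be computed in $\eta^{O(1)}$ operations from the first $\eta^{O(1)}$ Dirichlet coefficients of $L(s,\pi)$.
\end{lemma}

\begin{proof}
First let $x\in P_n$ with $|x^{\pm1}|\ll\eta^{O(1)}$. A non-zero term in \eqref{E:Four} has $\det D\asymp|\det x|^{-1}$, and $\gamma x$ lies in $U_nD^{-1}$ times a fixed compact set. So $\gamma$ has a representative with $|\gamma|\ll|x^{-1}|$, and all terms can be enumerated.

In general, move $x$ into a Siegel set. If some $a_i/a_{i+1}$ exceeds $\eta$, then $\varphi(x)$ is negligible. Otherwise scale $x$ so that $|x^{\pm1}|\ll\eta^n$. For a row $\b\xi\in\R^{n-1}$, let $\bar u(\b\xi)$ be the identity matrix with last row replaced by $(-\b\xi/\eta,1)$. For bounded $\b\xi$, the function $\varphi(x\bar u(\b\xi))$ is a polynomial of degree less than $M$, up to $O(\eta^{-M})$.

Given $\b\xi\in\{0,\dots,M\}^{n-1}$, round $\eta^{n+2}(\b\xi/\eta,1)x^{-1}$ to an integral row $\b z$. Then $\b zx$ is proportional to $(\b\xi'/\eta,1)$ with $\b\xi'=\b\xi+O(\eta^{-1})$. Choose $\gamma\in\Gamma_n$ with $|\gamma|\ll\eta^{O(1)}$ and last row proportional to $\b z$. A scalar multiple of $\gamma x\bar u(\b\xi')$ falls under the first case. Interpolation on the slightly perturbed grid of the $\b\xi'$ now gives the value at $\b0$.
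\end{proof}

\subsection{The Rankin--Selberg integral}
For $F$ in $\pi$, let $F^{(n)}$ be its restriction to $P_n$. For $m+1\le k<n$ and $x\in P_k$ put
\begin{equation}\label{E:Fk}
F^{(k)}(x):=\int_{[0,1]^k}F^{(k+1)}\begin{pmatrix}Tx&\b y\\0&1\end{pmatrix}e(-y_k)\,d\b y.
\end{equation}
This function is left invariant under $P_k(\Z)$.

Define $g\in U_{m+1}$ by letting the $j$-th column of $g^{-1}$ be the coefficient vector of $(1+z)^{j-1}$. Since $f$ acts as multiplication by $z$, the upper left $m\times m$ block of $gfg^{-1}$ is $f-1$. Thus
\begin{equation}\label{E:g}
\sigma\left(g^{-1}Yg\right)=\sigma(Y)-\tr Y\qquad(Y\in\mathfrak g_m).
\end{equation}
For $F'$ in the contragredient of $\pi'$ and $\psi\in C_c^\infty(\R)$, let
\[
\mathcal Z(\psi):=\int_{\Gamma_m\backslash G_m}F^{(m+1)}(hd_{m+1}g)\,\overline{F'(hd_m)}\,|\det h|^{it}\,\psi(\log|\det h|)\,dh.
\]
The first factor is the part of \eqref{E:Four}, at $x=hd_ng$, in which $\gamma$ and $D$ lie in $G_m$. The usual unfolding and Cauchy's identity \cite{Co} give
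\begin{equation}\label{E:RS}
\mathcal Z(\psi)=\sum_{\nu\ge1}\lambda(\nu)\nu^{-\frac{n-m}2-it}\int_\R\psi(y-\log\nu)\,d\mathfrak m(y).
\end{equation}
Here $\mathfrak m$ is the image under $h\mapsto\log|\det h|$ of the measure
\begin{equation}\label{E:m}
W_F(hd_ng)\,\overline{W_{F'}(hd_m)}\,|\det h|^{it}\,dh\qquad\text{on }U_m\backslash G_m.
\end{equation}

\section{A general construction}

This section describes functions which, up to an explicit phase, are almost polynomial on small sets.

\begin{definition}
A {\it box} is a symmetric convex polytope $\cB$ in $\mathfrak g_k$ or in $\mathfrak p_k$, with $O(1)$ rational vertices of $O(\log t)$ bits, such that:
\begin{enumerate}
\item $\cB$ contains a ball of radius $t^{-O(1)}$ of that space;
\item $\cB\cdot\cB\subset O(\eta^{-1})\cB$;
\item the elements of $\Delta^{-1}\cB\Delta$ are $O(\eta^{-1})$, for a given moderate diagonal $\Delta\in P_k$.
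\end{enumerate}
Let $\Gamma$ be $\Gamma_k$ in the first case and $P_k(\Z)$ in the second. A set of points $x$ is {\it $\cB$-separated} if the sets $\Gamma x(1+\cB)$ are disjoint. A left $\Gamma$-invariant function $F$ on $G_k$, respectively $P_k$, is {\it $(A,\cB)$-regular} if
\[
\nabla_{X_1}\cdots\nabla_{X_l}F\ll_l\eta^{-l}\qquad(l\ge0,\ X_i\in\cB),
\]
where $\nabla_X$ is the right derivative along $X$ minus $2\pi iA^2\sigma(X)$.
\end{definition}

\begin{theorem}\label{T:thin}
Given a box $\cB$, a number $1\le A\le t$, and a list $\cX$, one can find in $\eta^{O(1)}|\cX|$ operations a sublist $\mathcal Y$ and numbers $c_{x,y}\ll1$ with the following properties.
\begin{enumerate}
\item For each $x\in\cX$ only $O(1)$ of the $c_{x,y}$ are non-zero, and $F(x)-\sum_{y\in\mathcal Y}c_{x,y}F(y)$ is negligible for every $(A,\cB)$-regular $F$.
\item The list $\cX$ has a $\cB$-separated subset of size $\gg|\mathcal Y|$.
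\end{enumerate}
\end{theorem}

\begin{proof}
We first form clusters scale by scale, as for nets in doubling spaces \cite{HM}. For this step we replace $x$ by $x\Delta$ and so assume that $\Delta=1$. For $i\ge1$ let $\cB_i:=\cB+\{X\in\mathfrak g_k:|X|\le\eta^{-i}\}$. Then $\cB_i\cB_i\subset O(\eta^{-1})\cB_i$. Hence, for bounded $c,c'$,
\begin{equation}\label{E:grp}
(1+c\cB_i)^{\pm1}(1+c'\cB_i)^{\pm1}\subset1+2(c+c')\cB_i.
\end{equation}
The relation $y\in\Gamma_kx(1+\cB_i)$ fails unless $\frac34<|\det y/\det x|<\frac54$. In that range it says that $\gamma y\in x(1+\cB_i)$ for an integral matrix $\gamma$, whose determinant is then automatically $\pm1$. It can therefore be decided, and $\gamma$ found, by integer programming.

Start with one cluster. In round $i$, run through the points $y$ of each cluster. Attach $y$ to the first new center $x$ of that cluster with $y\in\Gamma_kx(1+\cB_i)$. If there is none, make $y$ a new center. By \eqref{E:grp}, the sets $\Gamma_kx(1+\frac14\cB_i)$ for the new centers of one cluster are disjoint. Comparing volumes, or using \eqref{E:pack} if $i=1$, we see that each cluster splits into $\eta^{O(1)}$ parts. So a round costs $\eta^{O(1)}|\cX|$.

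For bounded $i$ and $c$, a set $\Gamma_kz(1+c\cB_i)$ contains $O(1)$ centers of round $i$. Indeed, by \eqref{E:grp} and induction they come from $O(1)$ earlier clusters, and by volume each of these supplies $O(1)$.

Stop after a sufficiently large bounded number of rounds. Every $y$ with center $x$ then satisfies $\gamma y\in x(1+2\cB)$ with $\gamma\in\Gamma$. (In the case of $\mathfrak p_k$, the last row of $\gamma$ is $\b e_k^T+O(t^{O(1)}\eta^{-i})$, hence equal to $\b e_k^T$.) By the previous paragraph, a positive proportion of the centers form a $\cB$-separated set.

Write $\gamma y=xe^{X_y}$ with $X_y\in3\cB$. Taylor's formula along $s\mapsto xe^{sX}$ gives
\[
F\left(xe^X\right)=e\left(A^2\sigma(X)\right)Q(X)+O\left(\eta^{-M}\right)\qquad(X\in3\cB),
\]
where $Q$ is a polynomial of degree less than $M$, bounded on $3\cB$. Round the $X_y$ to $O(\log t)$ bits and apply Lemma \ref{L:num} (2) to their vectors of monomials of degree less than $M$. This selects $O(1)$ points in each cluster and yields the $c_{x,y}$.
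\end{proof}

We call the passage from $\cX$ to $\mathcal Y$ {\it thinning}. We now construct the functions to which it is applied. Fix a compactly supported cutoff $b\ge0$ on $\mathfrak u_n$ with $\int b=1$ and $b(0)>0$. Let $\varphi_0:=\varphi$, and for $1\le j\le K$ let
\begin{equation}\label{E:rec}
\varphi_j(x):=\int_{\mathfrak u_n}b(X)e(-A_j\sigma(X))\,\varphi_{j-1}\left(xe^{X/A_j}d_n\left(\eta^2\right)^{-1}\right)dX.
\end{equation}
These are smooth vectors of $\pi$. For $1\le A\le t$ consider the box
\[
\mathcal C_A:=\left\{X+Z:\ X\in\mathfrak g_n,\ |X|\le(A\eta)^{-1},\ Z\in\mathfrak z_n,\ |Z|\le\eta^{-1}\right\}.
\]

\begin{lemma}\label{L:packet}
The function $\varphi_j$ is $(A_j,\mathcal C_{A_j})$-regular. For $j\ge1$ we have
\begin{equation}\label{E:closed}
\varphi_j(x)=\int_{\mathfrak u_n}b_j(X)e(-A_j\sigma(X))\,\varphi\left(xe^{X/A_j}d_n\left(A_j^2\right)^{-1}\right)dX,
\end{equation}
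where $b_j$ is supported in a fixed compact set and $b_j-b\ll\eta^{-1}$ in every $C^l$-norm.
\end{lemma}

\begin{proof}
We have $b_1=b$. For $j\ge2$, insert \eqref{E:closed} for $j-1$, with variable $X'$, in \eqref{E:rec}. The argument of $\varphi$ becomes $xe^{X/A_j}e^{X''/A_j}d_n(A_j^2)^{-1}$, where
\[
X'':=\eta\,d_n\left(\eta^2\right)^{-1}X'd_n\left(\eta^2\right)\ll\eta^{-1},\qquad A_j\sigma(X'')=A_{j-1}\sigma(X').
\]
Replace $X$ by the variable $A_j\log(e^{X/A_j}e^{X''/A_j})$. This substitution is polynomial, preserves measure, and is within $O(\eta^{-1})$ of the identity. This proves \eqref{E:closed}.

Regularity is clear for $j=0$. Otherwise write $A=A_j$ and $d=d_n(A^2)$. Consider the integrals obtained from \eqref{E:closed} by replacing $b_j$ with $\beta$ in a bounded subset of $C_c^\infty(\mathfrak u_n)$, and $\varphi$ with a fixed right derivative $\widetilde\varphi$. Let $|Z|\le1$. It suffices to show that $\nabla_Z$ takes such an integral to $A$ times a bounded sum of such integrals, and that the factor $A$ is not needed for $Z\in\mathfrak z_n$.

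Put $Z_X:=e^{-X/A}Ze^{X/A}$. We must differentiate $y\mapsto\widetilde\varphi(yd^{-1})$ at $xe^{X/A}$ along $Z_X$. The part $Z_X^-$ gives the derivative of $\widetilde\varphi$ along $dZ_X^-d^{-1}$, whose entries are polynomials in $X$ with bounded coefficients. The part $Z_X^+$ is tangent to $U_n$. In the coordinate $X$ it is a vector field $AV(X/A)$, where $V$ is polynomial with bounded coefficients, $V(0)=Z^+$, and $\sigma(V(X/A))=\sigma(Z_X)$. Integrating by parts and subtracting $2\pi iA^2\sigma(Z)$ replaces $\beta$ by
\[
2\pi iA^2\left(\sigma(Z_X)-\sigma(Z)\right)\beta-{\rm div}\left(AV(X/A)\beta\right).
\]
This is $O(A)$ in every $C^l$-norm. If $Z\in\mathfrak z_n$, then $Z^+=0$ and $\sigma([Z,X])=0$, so it is $O(1)$.
\end{proof}

By the regularity of $\varphi_{j-1}$, the left invariant derivatives of order $l$ of the function $u\mapsto e(-A_{j-1}^2\sigma(u))\varphi_{j-1}(x'u)$ on $U_n$ are $O(A_{j-1}^l)$. The integrand in \eqref{E:rec} is $b(X)$ times such a function at $u=d_n(\eta^2)e^{X/A_j}d_n(\eta^2)^{-1}$. So Lemma \ref{L:num} (1) applies with $\Omega=\eta^{2n}$. Up to a negligible error,
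\begin{equation}\label{E:step}
\varphi_j(x)=\sum_{i\le\eta^{O(1)}}c_i\,\varphi_{j-1}\left(xu_id_n\left(\eta^2\right)^{-1}\right),
\end{equation}
where $\sum|c_i|\ll1$ and the $u_i=1+O(A_j^{-1})$ are rational elements of $U_n$.

\begin{proposition}\label{P:table}
The values of $\varphi_j$ on a list $\cX$ can be computed in $\eta^{O(1)}(|\cX|+A_j^{n(n-1)})$ operations.
\end{proposition}

\begin{proof}
Thin $\cX$ with respect to $\mathcal C_{A_j}$, which has volume $\asymp\eta^{-n^2}A_j^{-n(n-1)}$. By \eqref{E:pack}, at most $\eta^{O(1)}A_j^{n(n-1)}$ points remain. Use \eqref{E:step} to pass to a list for $\varphi_{j-1}$, and repeat. For $j=0$ use Lemma \ref{L:base}. There are $O(1)$ steps, and each multiplies the earlier errors by $O(1)$.
\end{proof}

\section{Resonant points on closed orbits}

In this section $\eta^3\le A\le t$, $1\le\kappa\le t^{O(1)}$, and $\delta:=(A\eta)^{-1}$. Let
\[
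\cB=\cB_{A,\kappa}:=\left\{\begin{pmatrix}Y&\b w\\0&0\end{pmatrix}\in\mathfrak p_k:\ |Y|\le\delta,\ \left|\b e_{k-1}^TY\right|\le\frac\delta\kappa,\ |\b w|\le\delta\kappa\right\}.
\]
This is a box, with $\Delta=\diag(\kappa,\dots,\kappa,1)$. Matrix multiplication also shows that
\begin{equation}\label{E:sig}
A^2\sigma(XX')\ll\eta^{-2}\qquad(X,X'\in\cB).
\end{equation}
Call $x\in P_k$ {\it resonant} for $c\cB$ if $A^2\sigma(X)$ is within $\frac16$ of an integer whenever $X\in c\cB$ and $xXx^{-1}$ is integral. This can be tested by integer programming. For $\b v\in\R^k$ let
\[
\cO_k(\b v):=\{x\in P_k:\ x\b v=\b e_{m+1}\}.
\]

\begin{theorem}\label{T:count}
Let $m+2\le k\le n$. Suppose that $v_1>0$, $|\b v|\ll v_1$, and $v_k=0$, and put $\tau:=A^{2(k-1)}v_1$. A $\cB$-separated set of moderate points of $\cO_k(\b v)$, all resonant for $\frac14\cB$, has size $\ll\eta^{O(1)}S_k(\tau)$, where
\[
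S_k(\tau):=\tau+\sum_{s=2}^{k-1}\tau^sA^{-s^2}.
\]
\end{theorem}

Two lemmas precede the proof. The first explains why only resonant points matter.

\begin{lemma}\label{L:res}
If $F$ is $(A,\cB)$-regular and $x$ is not resonant for $\cB$, then $F(x)$ is negligible.
\end{lemma}

\begin{proof}
Let $X$ violate the condition. The integral matrix $x(1+X)x^{-1}$ has determinant $1+o(1)$, so it lies in $P_k(\Z)$. Put $X':=\log(1+X)\in2\cB$ and $\vartheta:=A^2\sigma(X')$. By \eqref{E:sig}, $|e(\vartheta)-1|\gg1$. The function $s\mapsto F(xe^{sX'})e(-s\vartheta)$ equals $F(x)e(-s\vartheta)$ at integers, and its $M$-th derivative is $O(\eta^{-M})$. Its $M$-th difference gives $F(x)(e(-\vartheta)-1)^M\ll\eta^{-M}$.
\end{proof}

The second lemma is a mean value estimate. Let $k\ge2$, $r:=k-2$, and $\alpha>0$. The set $H_k(\alpha):=\{x\in P_k:x\b e_1=\alpha\b e_1\}$ consists of the matrices
\[
x=\begin{pmatrix}1&\b u&z\\0&1&\b w\\0&0&1\end{pmatrix}\diag(\alpha,h,1),\qquad h\in G_r.
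\]
We give it the measure $dx:=d\b u\,d\b w\,dz\,dh$. The group $H_k(\Z):=\Gamma_k\cap H_k(1)$ acts on the left. A fundamental domain is obtained by taking $\b u,\b w,z$ modulo $1$ and $h$ modulo $\Gamma_r$. Let $q$ and $p$ be the upper left and lower right blocks of $x$ of size $k-1$.

Put $J:=A^2$ and let $R\asymp A\eta^2$, so that $R=o(J)$. Let $\mathcal E_\kappa$ be the set of square matrices of size $k-1$ whose last row is bounded by $R/\kappa$, whose other entries in the last column are bounded by $R\kappa$, and whose remaining entries are bounded by $R$. Let $\varpi\in G_{k-1}$ differ from the identity only by bounded entries below the diagonal in the first column. Define
\[
\mathcal N(x):=\#\left\{\Xi\in M_{k-1}(\Z):\ p^{-1}\Xi q\in(J+\mathcal E_\kappa)\varpi\right\}.
\]

\begin{lemma}\label{L:mean}
Let $\tau:=J^{k-1}/\alpha$. The integral of $\mathcal N$ over the part of $H_k(\Z)\backslash H_k(\alpha)$ on which $\Gamma_rh$ contains a moderate matrix is $\ll\eta^{O(1)}S_k(\tau)$.
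\end{lemma}

\begin{proof}
We use induction on $k$. For $k=2$ the integer $\Xi$ lies in $[\frac\tau2,2\tau]$, and the claim follows. For $k\ge3$ write $\Xi=\left(\begin{smallmatrix}\b c&C\\\mu&\b d\end{smallmatrix}\right)$ with $C\in M_r(\Z)$. Then
\[
p^{-1}\Xi q=\begin{pmatrix}\alpha h^{-1}(\b c-\mu\b w)&h^{-1}\left(C-\b w\b d+(\b c-\mu\b w)\b u\right)h\\ \alpha\mu&(\b d+\mu\b u)h\end{pmatrix}.
\]

{\it The terms with $\mu\ne0$.} Cover $(J+\mathcal E_\kappa)\varpi$ by $O(\kappa^r)$ sets, in each of which the first $r$ rows vary by $O(R)$ and the last row by $O(R/\kappa)$. Fix one of them. There are $O(1+R/\alpha)$ values of $\mu$. Since $\mu\ne0$, the average over $\b w$ of the number of $\b c$ is a volume, namely $O(R^r\alpha^{-r}|\det h|)$. Likewise the average over $\b u$ of the number of $\b d$ is $O((R/\kappa)^r|\det h|^{-1})$.

Take $h$ in a Siegel set, with diagonal part $a$. If all other variables are fixed, two admissible matrices $C$ differ by $O(Ra_i/a_j)$ in the entry $(i,j)$. So there are $O(R^{r^2}\prod_{i<j}a_i/a_j)$ of them. The product cancels the density of Haar measure, and the integral over $\log a$ gives $O((\log t)^r)$. The total is
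\[
\ll\left(1+\frac R\alpha\right)\alpha^{-r}R^{r^2+2r}(\log t)^r\ll\eta^{O(1)}\left(\tau^rA^{-r^2}+\tau^{r+1}A^{-(r+1)^2}\right).
\]

{\it The terms with $\mu=0$.} The last row gives $\varpi_{r+1,1}\ll R/(J\kappa)$ and $\b dh=J\b e_r^T+O(R/\kappa)$. By the first relation,
\begin{equation}\label{E:rows}
\begin{gathered}
\text{the first $r$ rows of $p^{-1}\Xi q-J\varpi$ are $O(R\kappa)$}\\
\text{in the last column and $O(R)$ elsewhere.}
\end{gathered}
\end{equation}
By the second, $\b d$ is a positive integer $\ell$ times a primitive row. As the lattice $\Z^rh$ has a moderate basis, $\ell\ll t^{O(1)}$. Unfold the sum over primitive rows. Then $\b d=\ell\b e_r^T$, and $h$ runs through $P_r(\Z)\backslash G_r$.

With $\beta:=J/\ell$ we can write
\[
h=h'\left(1+\b e_r\b\epsilon\right),\qquad h'=\beta\begin{pmatrix}h''&\b w'\\0&1\end{pmatrix},
\]
where $\b\epsilon$ is a row with $|\b\epsilon|\ll R/(J\kappa)$. Here $h''$ runs modulo $\Gamma_{r-1}$, the column $\b w'$ runs modulo $1$, and
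\[
dh\asymp|\det h''|^{-1}\,dh''\,d\b w'\,d\b\epsilon.
\]
The lattice $\Z^{r-1}h''$ is a projection of $\beta^{-1}\Z^rh'$. It has generators of size $t^{O(1)}$ and covolume $\gg t^{-O(1)}$, hence a moderate basis. Replacing $h$ by $h'$ multiplies $p^{-1}\Xi q$ on the left by $\diag(1+\b e_r\b\epsilon,1)$ and on the right by $\diag(1,1+\b e_r\b\epsilon)^{-1}$. This changes the entries by $O((J+R\kappa)|\b\epsilon|)=O(R)$, so \eqref{E:rows} persists.

After this replacement, $x':=q/\beta$ lies in $H_{k-1}(\alpha/\beta)$. Its parameter is $\tau/\ell$, and $dx'=d\b u\,d\b w'\,dh''$. Let $\Xi'$ be the upper left $r\times r$ block of $\Xi$. The corresponding block of $p^{-1}\Xi q$ is $p'^{-1}\Xi'q'$, where $p',q'$ are the blocks of $x'$. Thus $\Xi'$ is counted by $\mathcal N(x')$, formed with $\kappa=1$, a constant multiple of $R$, and the upper left block of $\varpi$.

The first $r$ entries of the last column are $\beta h'^{-1}(C\b e_r-\ell\b w)$, plus terms that involve neither $C\b e_r$ nor $\b w$. Summing over $C\b e_r$ and integrating over $\b w$ therefore gives $O((R\kappa)^r|\det h''|)$. The integral over $\b\epsilon$ gives $O((R/J\kappa)^r)$. Together with $|\det h''|^{-1}$ these factors are $O((R^2/J)^r)=\eta^{O(1)}$. By induction, the terms with $\mu=0$ contribute
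\[
\ll\eta^{O(1)}\sum_{\ell\ll t^{O(1)}}S_{k-1}\left(\frac\tau\ell\right)\ll\eta^{O(1)}S_{k-1}(\tau).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:count}]
Let $\varpi\in G_{k-1}\subset P_k$ be the identity with first column replaced by $\b v/v_1$. Let $\gamma_0\in P_k(\Z)$ be the permutation matrix exchanging $\b e_1$ and $\b e_{m+1}$. We identify $\cO_k(\b v)$ with $H_k(\alpha)$, where $\alpha=1/v_1$, through $x\mapsto\gamma_0x\varpi$.

Let $\mathfrak s:=\{X\in\mathfrak p_k:X\b v=\b0\}$. Deleting the first column and the last row identifies $\mathfrak s$ with $M_{k-1}(\R)$, and $\sigma$ with the trace. In these coordinates
\[
\Lambda_x:=\left\{X\in\mathfrak s:\ xXx^{-1}\text{ is integral}\right\}=\varpi q^{-1}M_{k-1}(\Z)p.
\]
This lattice has covolume $\alpha^{1-k}$, and its dual for the trace form is $\Lambda_x^*=p^{-1}M_{k-1}(\Z)q\varpi^{-1}$. Since $v_k=0$, the set $\cB':=\cB\cap\mathfrak s$ is comparable to a coordinate box. The ball of radius $\eta$ for the dual norm $\|\xi\|:=\sup_{X\in\cB'}|\tr(\xi X)|$ is comparable to $\mathcal E_\kappa$.

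By rescaling a fixed function, choose a smooth $\rho\ge0$ on $\mathfrak s$ which is supported in $\frac14\cB'$ and equals $1$ on $4c\cB'$, for a small constant $c>0$. Let $s(x):=\#(\Lambda_x\cap4c\cB')\ge1$ and $V:=\alpha^{k-1}\vol(\cB')$. For $x$ in the given set, resonance and Poisson summation yield
\[
\frac{s(x)}2\le\Bigg|\sum_{X\in\Lambda_x}\rho(X)e(J\tr X)\Bigg|\ll_lV\sum_{\xi\in\Lambda_x^*}(1+\|\xi-J\|)^{-l}.
\]
As $x$ is moderate, the terms with $\|\xi-J\|>\eta$ contribute $o(1)$ once $l$ is large. So $\gg s(x)/V$ elements of $\Lambda_x^*$ satisfy $\|\xi-J\|\le\eta$.

Conjugation by an element of $1+c\cB'$ maps $\cB'$ into $2\cB'$. By \eqref{E:sig} it changes $J\sigma$ on $\cB'$ by $o(1)$. Hence, for a suitable $R\asymp A\eta^2$, we have $\mathcal N\gg s(x)/V$ on all of $x(1+c\cB')$. This set has measure $\asymp V$. By \eqref{E:grp}, its projection to $H_k(\Z)\backslash H_k(\alpha)$ is at most $s(x)$-to-one. The integral of $\mathcal N$ over the image is therefore $\gg1$. The images for different $x$ are disjoint, and Lemma \ref{L:mean} finishes the proof.
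\end{proof}

\section{Calculation of $\mathcal Z(\psi)$ and the proofs of Theorem \ref{T:sum} and Theorem \ref{T:main}}

From now on $F:=\varphi_K$ and $F':=\varphi'_K$, where $F'$ is formed with a cutoff $b'$. Put $\tau:=T^m$ and $A_*:=\tau^{1/(2n-1)}$. As $K$ is large and $m<n$, we have $\eta^3\le A_*\le A_K$. The function $s-\frac{s^2}{2n-1}$ increases for $s\le n-1$ and has the value $\theta>1$ at $s=n-1$. Thus
\begin{equation}\label{E:theta}
A_*^{n(n-1)}=\tau^\theta,\qquad S_n(\tau)\ll\tau^\theta\quad\text{for }A\ge A_*.
\end{equation}

\subsection{Values along the orbit}
Let $\b p$ be the coefficient vector of $(1+z)^m$, padded with zeros. For $m+1\le k\le n$ set $\cO_k:=\cO_k(T^{m+1-k}\b p)$.

\begin{proposition}\label{P:orbit}
The values of $F^{(k)}$ on a list $\cX\subset\cO_k$ can be computed in $\eta^{O(1)}(|\cX|+\tau^\theta)$ operations.
\end{proposition}

\begin{proof}
{\it The case $k=n$.} Begin with $j=K$. As long as $A_j\ge A_*$, let $\cB=\cB_{A_j,1}\subset\mathcal C_{A_j}$ and proceed as follows. Discard the points that are not resonant for $\cB$, which Lemma \ref{L:res} allows. Thin the rest, and pass to a list for $\varphi_{j-1}$ by \eqref{E:step}. Once $A_j<A_*$, finish with Proposition \ref{P:table} and \eqref{E:theta}. It remains to show that at level $j$, with $A=A_j\ge A_*$, every $\cB$-separated set of resonant points of the list has size $\ll\eta^{O(1)}\tau^\theta$.

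Let $\b v:=T^{m+1-n}d_n(T/A^2)\b p$. Then $|\b v|\asymp v_1=\tau A^{-2(n-1)}$. For a point $x$ at level $j$, put $\b v':=x^{-1}\b e_{m+1}$. We claim that
\[
\b v'=\b v+O(v_1/A),\qquad v_n'=v_n.
\]
For $j=K$ we have $\b v'=\b v$. A step \eqref{E:step} applies $d_n(\eta^2)u_i^{-1}$ to $\b v'$ and $d_n(\eta^2)$ to $\b v$. The claim follows, because $u_i=1+O(1/A)$ and $d_n(\eta^2)$ stretches the first coordinate most.

Hence $Z:=(\b v'-\b v)\b e_1^T/v_1$ lies in $\mathfrak p_n$ and is $O(1/A)$, and $x_0:=x(1+Z)$ lies in $\cO_n(\b v)$. If $x$ is resonant for $\cB$, then the defining condition holds on $\frac12\cB$ with $\frac1{12}$ in place of $\frac16$, as one sees by applying it to $X$ and $2X$. Conjugation by $1+Z$ changes $A^2\sigma$ on $\cB$ by $O(\eta^{-1})$. So $x_0$ is resonant for $\frac14\cB$.

Take a maximal $\cB$-separated set of the $x_0$. Every $x$ lies in $P_n(\Z)y(1+O(\eta)\cB)$ for some $y$ in this set, and each such neighborhood contains $\eta^{O(1)}$ separated points. So it is enough to count the $y$. If $m\le n-2$, we use Theorem \ref{T:count} and \eqref{E:theta}.

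If $m=n-1$, then $\b v=(\b v_0,1)^T$, with $|\b v_0|\asymp\tau A^{-2m}\ge1$, and $y=\left(\begin{smallmatrix}h&-h\b v_0\\0&1\end{smallmatrix}\right)$. Replacing $h$ by $h(1+Y)$, with $|Y|,|Y\b v_0|\le\delta$, moves $y$ within $y(1+\cB)$. These $Y$ fill a volume $\gg\delta^{m^2}|\b v_0|^{-m}$. By \eqref{E:pack} for $G_m$, the number of $y$ is $\ll\eta^{O(1)}\tau^mA^{-m^2}\ll\eta^{O(1)}\tau^\theta$.

{\it The passage from $k+1$ to $k$.} Now let $A=A_K$, so that $A^2=T$. For $\b y\in\R^k$ write $u(\b y):=\left(\begin{smallmatrix}1&\b y\\0&1\end{smallmatrix}\right)$. Fix a compactly supported cutoff $b_0\ge0$ on $\R^k$ with integral $1$. Define $\Phi_0:=F^{(k+1)}$ and
\begin{equation}\label{E:Phi}
\Phi_i(x):=\int_{\R^k}b_0(\b y)e\left(-A\eta^iy_k\right)\Phi_{i-1}\left(xu\left(\eta^i\b y/A\right)\right)d\b y.
\end{equation}
By Lemma \ref{L:packet} and \eqref{E:Fk}, $\Phi_0$ is $(A,\cB_{A,1})$-regular. We claim that $\Phi_i$ is $(A,\cB_{A,\kappa})$-regular with $\kappa=\eta^i$, for bounded $i$.

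Combining the convolutions gives
\[
\Phi_i(x)=\int_{\R^k}\beta(\b y)e(-A\kappa y_k)\Phi_0\left(xu(\kappa\b y/A)\right)d\b y,
\]
with $\beta$ in a bounded subset of $C_c^\infty(\R^k)$. Differentiate in $x$ along $X=\left(\begin{smallmatrix}Y&\b w\\0&0\end{smallmatrix}\right)$. This produces the derivative of $\Phi_0$ along $Y$, and its derivative in $\b y$ along the vector field $\b V:=\frac A\kappa\b w+Y\b y$. After integration by parts, $\nabla_X\Phi_i$ is a sum of two integrals of the same shape. In the first, $\Phi_0$ is replaced by $\nabla_Y\Phi_0$. In the second, $\beta$ is replaced by
\[
2\pi iA\kappa\left(\b e_k^TY\b y\right)\beta-{\rm div}(\beta\b V).
\]
For $X\in\cB_{A,\kappa}$ both gain a factor $\eta^{-1}$. Iterating proves the claim. In particular, Lemma \ref{L:num} (1) applies to \eqref{E:Phi} with $\Omega=\eta$. Thus a value of $\Phi_i$ reduces to $\eta^{O(1)}$ values of $\Phi_{i-1}$.

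For $x\in\cX$ let $\widetilde x:=\diag(Tx,1)$. We have $\widetilde xu(\b y)=u(Tx\b y)\widetilde x$. Let $\phi_{\b c}\ll1$, for $\b c\in\Z^k$, be the Fourier coefficients of the periodic function $\b y\mapsto\Phi_0(u(\b y)\widetilde x)$. Since $\b e_k^Tx=\b e_k^T$,
\[
\Phi_I(\widetilde x)=\sum_{\b c}\phi_{\b c}\prod_{i=1}^I\int_{\R^k}b_0(\b y)\,e\left(A\eta^i(\b c-\b e_k)^Tx\b y\right)d\b y.
\]
The term $\b c=\b e_k$ is $F^{(k)}(x)$. Choose the least $I$ with $\eta^I\ge t|x^{-1}|$ for all $x\in\cX$. Then $I=O(1)$ and $\eta^I\ll t^{O(1)}$, and the factor $i=I$ makes the sum of all other terms negligible.

So it suffices to compute $\Phi_I$ at the points $\widetilde x$. They lie in $\cO_{k+1}$, and this set is stable under right multiplication by $u(\b y)$. For $i=I,\dots,1$, discard the non-resonant points, thin with respect to $\cB_{A,\eta^i}$, and pass to a list for $\Phi_{i-1}$. Theorem \ref{T:count} applies with parameter $T^kT^{m-k}=\tau$. By \eqref{E:theta}, each thinned list has size $\ll\eta^{O(1)}\tau^\theta$. We arrive at a list for $F^{(k+1)}$ in $\cO_{k+1}$, which completes the induction.
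\end{proof}

\begin{proposition}\label{P:Z}
Let $\psi$ be supported in an interval of bounded length on which $e^{\pm y}\ll t^{O(1)}$. Suppose that its derivatives are bounded and that its values can be computed in $\eta^{O(1)}$ operations. Then $\mathcal Z(\psi)$ can be computed in $\eta^{O(1)}\tau^\theta$ operations.
\end{proposition}

\begin{proof}
After replacing $h$ by $hd_m^{-1}$, the integrand is a known constant of modulus one times
\[
F^{(m+1)}\left(\diag(Th,1)g\right)\overline{F'(h)}\,|\det h|^{it}\,\psi\left(\log|\det h|-\log\det d_m\right).
\]
By \eqref{E:g} and $t=2\pi T+O(1)$, the phases in the operators $\nabla$ for the first two factors cancel the oscillation of the third. So the right derivatives of order $l$ of the integrand are $O(A_K^l)$. On a Siegel set the same holds for the derivatives in the coordinates $(u,\log a,o)$.

Let $\chi_0\ge0$ be a product of cutoffs in the $u_{ij}$ and the $\log(a_i/a_{i+1})$. Choose it equal to $1$ on a Siegel set meeting every coset, and supported in a larger Siegel set $\mathfrak S$. We integrate over $G_m$ against $\chi(h):=\chi_0(h)/\sum_\gamma\chi_0(\gamma h)$. If $h,\gamma h\in\mathfrak S$, then $\gamma$ lies in a fixed finite set, and $a_i/a_{i+1}\ll1$ unless $\gamma$ is block upper triangular of type $(i,m-i)$ \cite{Bor}. Hence $u(\gamma h)$ and $a(\gamma h)a(h)^{-1}$ are smooth functions of variables confined to a compact set. Therefore $\chi$ has bounded derivatives in these coordinates.

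By \eqref{E:closed} and the rapid decay of $\varphi'$, we may cut off smoothly to $a_i/a_{i+1}\le t^{O(1)}$. Using fixed charts on the orthogonal group, Lemma \ref{L:num} (1) gives a quadrature with $\eta^{O(1)}T^{m^2/2}$ nodes, which we round to rational points. Note that $T^{m^2/2}=\tau^{m/2}\le\tau^\theta$. Proposition \ref{P:table} supplies the values of $F'$. Since $g\b p=\b e_{m+1}$, the points $\diag(Th,1)g$ lie in $\cO_{m+1}$, and Proposition \ref{P:orbit} supplies those of $F^{(m+1)}$.
\end{proof}

\subsection{The local integral}
Let $\mathfrak m_j:=\int y^j\,d\mathfrak m(y)$, and again write $A=A_K$.

\begin{lemma}\label{L:local}
The cutoffs $b$ and $b'$ can be chosen, depending only on $n$ and $m$, so that the following holds. The measure $\mathfrak m$ is supported in a fixed bounded interval. Its total variation is $\asymp|\mathfrak m_0|$, and $|\mathfrak m_0|^{\pm1}\ll t^{O(1)}$. Its variation outside an interval $|y|\ll\eta/A$ is $O_l(t^{-l})$ for every $l$.
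\end{lemma}

\begin{proof}
Put $W(x):=W_F(d_nx)$ and $W'(h):=W_{F'}(d_mh)$. These functions inherit the derivative bounds of Lemma \ref{L:packet}, and $W(ux)=e(T\sigma(u))W(x)$ for $u\in U_n$. Conjugating $h$ by $d_m$ turns \eqref{E:m} into a power of $T$ times
\[
W(hg)\overline{W'(h)}|\det h|^{it}dh.
\]
By \eqref{E:closed} and the choice of $\varphi$, this is supported where $|\det h|\asymp1$, on a set of volume $t^{O(1)}$.

We first locate $W$ on $P_n$. Let $x\in P_n$, $Z\in\mathfrak u_n$, and $X:=x^{-1}Zx$. Then $W(xe^{sX})=e(Ts\sigma(Z))W(x)$. Differentiating repeatedly shows that $W(x)\ll_l\eta^{-l}$ for all $l$, unless
\[
|\sigma(Z)-\sigma(X)|\le\frac\eta A|X|\qquad\text{for all }Z\in\mathfrak u_n.
\]
In the latter case the Hahn--Banach theorem gives $\xi=f+O(\eta/A)$ such that $x\xi x^{-1}-f$ is upper triangular. Let $\mathcal K(\xi)$ be the matrix with $i$-th row $\b e_n^T\xi^{n-i}$. Then $\mathcal K(\xi)=1+O(\eta/A)$, while $\mathcal K(\xi)x^{-1}=\mathcal K(x\xi x^{-1})\in U_n$. So $x\in U_n(1+O(\eta/A))$. Since $g\in U_n$ is fixed, we may restrict the integral to $h=e^{Y/A}$, with $Y\in\mathfrak g_m$ lower triangular and $|Y|\ll\eta$. This proves the last assertion.

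Next let $Z\in\mathfrak p_n$ with $|Z|\ll\eta$, and let $X\in\mathfrak u_n$ be bounded. Write $e^{Z/A}e^{X/A}=ux$ with $u\in U_n$ and $x$ lower triangular. The Baker--Campbell--Hausdorff formula gives
\[
T\sigma(u)=A\sigma(Z+X)+Q(Z)+\sigma([Z,X])+O\left(\frac{\eta^3}A\right),\qquad Q(Z):=\tfrac12\sigma\left([Z^-,Z^+]\right).
\]
Moreover $\omega(d_nxd_n^{-1})=1$. With $\widehat b(Z):=\int b(X)e(\sigma([Z,X]))\,dX$, formula \eqref{E:closed} therefore yields
\[
W\left(e^{Z/A}\right)=e\left(A\sigma(Z)+Q(Z)\right)\widehat{b_K}(Z)+O\left(\frac{\eta^3}A\right).
\]
The same holds for $W'$ on $P_m$. Now $e^{Y/A}$ is a lower triangular element of $P_m$ times an element $1+O(\eta/A)$ of $\mathfrak z_m$. The function $W'$ has bounded derivatives along $\mathfrak z_m$, and $\widehat{b'_K}$ is invariant under translation by $\mathfrak z_m$. Hence $W'(e^{Y/A})=\widehat{b'_K}(Y)+O(\eta^3/A)$.

We have $W(e^{Y/A}g)=e(T\sigma(g))W(e^{Z/A})$ with $Z=g^{-1}Yg$. By \eqref{E:g}, the factor $e(A\sigma(Z))$ cancels $|\det h|^{it}$ up to $O(\eta/A)$. The linear map sending $Y$ to the functional $\sigma([Z,\cdot\,])$ on $\mathfrak u_n$ is injective. Indeed, if the functional vanishes, then $[f,Z]$ is upper triangular. Thus $[f,Z^-]=0$, so $Z^-\in\mathfrak z_n\cap\mathfrak p_n=0$, and then $Y\in\mathfrak u_n$ forces $Y=0$. Consequently $\widehat{b_K}(g^{-1}Yg)$ decays rapidly in $Y$, uniformly in $t$.

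Since $K$ is large, the error terms integrate to $o(1)$. Let $C_t$ collect the constant factors, so that $|C_t|^{\pm1}\ll t^{O(1)}$. Then $\mathfrak m$ has total variation $O(|C_t|)$, and
\[
\frac{\mathfrak m_0}{C_t}\longrightarrow\int e\left(Q\left(g^{-1}Yg\right)\right)\widehat b\left(g^{-1}Yg\right)\overline{\widehat{b'}(Y)}\,dY\qquad(t\to\infty).
\]
It remains to make this limit non-zero. Fix $b'$, and replace $b(X)$ by $c^{-\dim\mathfrak u_n}b(X/c)$. As $c\to\infty$, the integral multiplied by $c^{m(m+1)/2}$ tends to $\int\widehat b(g^{-1}Yg)\,dY$. By Fourier inversion this is a positive multiple of the integral of $b$ over a linear subspace. It is positive because $b\ge0$ and $b(0)>0$. So any sufficiently large fixed integer $c$ works.
\end{proof}

\subsection{Proof of Theorem \ref{T:sum}}
Let $\chi$ be a cutoff supported in $[-\frac14,\frac14]$ and equal to $1$ near $0$. By Lemma \ref{L:local}, only $\nu=1$ matters in \eqref{E:RS} for $\psi(y)=y^j\chi(y)$. So Proposition \ref{P:Z} computes the moments $\mathfrak m_j$ for $j<M$. They satisfy $\mathfrak m_j\ll\eta^{-j}|\mathfrak m_0|$. Define $\beta_j$ by
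\[
\Bigg(\sum_{j<M}\frac{\mathfrak m_j}{j!}z^j\Bigg)\Bigg(\sum_{j<M}\beta_jz^j\Bigg)\equiv1\pmod{z^M}.
\]
Then $\beta_j\mathfrak m_0$ is a polynomial in the ratios $\mathfrak m_i/\mathfrak m_0$, and is $O(\eta^{-j})$. Hence the $\beta_j$ can be computed, and the coefficients of degree at least $M$ in the product are $O(\eta^{-M})$. Put
\[
\psi_0(y):=e^{-\frac{n-m}2y}\,w\left(\frac{e^{-y}}N\right),\qquad\psi:=\sum_{j<M}\beta_j\psi_0^{(j)}.
\]
By Taylor's formula and Lemma \ref{L:local}, the integral $\int\psi(y-\log\nu)\,d\mathfrak m(y)$ differs negligibly from $\psi_0(-\log\nu)=\nu^{(n-m)/2}w(\nu/N)$. Both vanish unless $\nu\asymp N$. As $\lambda(\nu)$ grows at most polynomially, \eqref{E:RS} shows that $\mathcal Z(\psi)$ is the required sum up to a negligible error.

After division by a factor $t^{O(1)}$, the function $\psi$ satisfies the hypotheses of Proposition \ref{P:Z}. The total cost is $\eta^{O(1)}T^{m\theta}$, and Dirichlet coefficients are used only in Lemma \ref{L:base}. Choosing $K$ and then $M$ as in Section 2.1 completes the proof. \qed

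\subsection{Proof of Theorem \ref{T:main}}
Let $V$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $X\asymp t^{mn+1}$ be a power of $2$. The function $L(s,\pi\times\pi')$ is entire and of polynomial growth in vertical strips. Its functional equation gives $L(\frac12+it+z,\pi\times\pi')\ll_l(t+|z|)^{mnl}$ on ${\rm Re}(z)=-l\le-2$. Mellin inversion and a shift to this line yield
\[
\sum_{\nu\ge1}\lambda(\nu)\nu^{-\frac12-it}V\left(\frac\nu X\right)=L\left(\tfrac12+it,\pi\times\pi'\right)+O_l\left(t^{-l}\right).
\]
With $w(x):=x^{-1/2}(V(x)-V(2x))$, the left-hand side equals
\[
\sum_{N=1,2,4,\dots,X}N^{-\frac12}\sum_{\nu\ge1}\lambda(\nu)\nu^{-it}w\left(\frac\nu N\right).
\]
Theorem \ref{T:sum}, with $B+1$ and $\frac\varepsilon2$ in place of $B$ and $\varepsilon$, applies to each of these $O(\log t)$ inner sums. \qed

\begin{thebibliography}{99}

\bibitem{Bo} A. Booker, {\it Artin's conjecture, Turing's method, and the Riemann hypothesis}, Experiment. Math. {\bf 15} (2006).

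\bibitem{Bor} A. Borel, {\it Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{CDY} E. Cand\`es, L. Demanet, and L. Ying, {\it A fast butterfly algorithm for the computation of Fourier integral operators}, Multiscale Model. Simul. {\bf 7} (2009).

\bibitem{Co} J. Cogdell, {\it Lectures on $L$-functions, converse theorems, and functoriality for ${\rm GL}_n$}, in: Lectures on automorphic $L$-functions, Fields Inst. Monogr. {\bf 20}, Amer. Math. Soc., 2004.

\bibitem{Do} T. Dokchitser, {\it Computing special values of motivic $L$-functions}, Experiment. Math. {\bf 13} (2004).

\bibitem{FR} D. Farmer and N. Ryan, {\it Evaluating $L$-functions with few known coefficients}, LMS J. Comput. Math. {\bf 17} (2014).

\bibitem{HM} S. Har-Peled and M. Mendel, {\it Fast construction of nets in low-dimensional metrics and their applications}, SIAM J. Comput. {\bf 35} (2006).

\bibitem{Hi} G. Hiary, {\it Fast methods to compute the Riemann zeta function}, Ann. of Math. {\bf 174} (2011).

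\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro, and J. Shalika, {\it Rankin--Selberg convolutions}, Amer. J. Math. {\bf 105} (1983).

\bibitem{JS} H. Jacquet and J. Shalika, {\it On Euler products and the classification of automorphic representations I}, Amer. J. Math. {\bf 103} (1981).

\bibitem{LLL} A. K. Lenstra, H. W. Lenstra, and L. Lov\'asz, {\it Factoring polynomials with rational coefficients}, Math. Ann. {\bf 261} (1982).

\bibitem{Le} H. W. Lenstra, {\it Integer programming with a fixed number of variables}, Math. Oper. Res. {\bf 8} (1983).

\bibitem{Ne} P. Nelson, {\it Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{NV} P. Nelson and A. Venkatesh, {\it The orbit method and analysis of automorphic forms}, Acta Math. {\bf 226} (2021).

\bibitem{OS} A. Odlyzko and A. Sch\"onhage, {\it Fast algorithms for multiple evaluations of the Riemann zeta function}, Trans. Amer. Math. Soc. {\bf 309} (1988).

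\bibitem{Ro} F. Rodier, {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, in: Non-commutative harmonic analysis, Lecture Notes in Math. {\bf 466}, Springer, 1975.

\bibitem{Ru} M. Rubinstein, {\it Computational methods and experiments in analytic number theory}, in: Recent perspectives in random matrix theory and number theory, Cambridge Univ. Press, 2005.

\bibitem{Sh} T. Shintani, {\it On an explicit formula for class-$1$ ``Whittaker functions'' on ${\rm GL}_n$ over $P$-adic fields}, Proc. Japan Acad. {\bf 52} (1976).

\bibitem{Vi} P. Vishe, {\it Rapid computation of $L$-functions for modular forms}, Int. Math. Res. Not. (2013), arXiv:1108.4887.

\end{thebibliography}

\end{document}
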